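\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}

\begin{document}
\title{The approximation property and the Brin--Thompson groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Brin's two-dimensional Thompson group $2V$ does not have the approximation property of Haagerup and Kraus. The proof puts random group elements on the vertices of trees, where Jones' construction of links puts crossings. For $F$ and the oriented Thompson group $\vec F$ the same construction shows that no finite number of bounded limits leads from the finitely supported functions to the constant function.
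\end{abstract}

\section{Introduction}

Elements of Thompson's group $F$ are pairs of planar rooted binary trees \cite{CFP}. Jones \cite{J1,J2} found that this description is a source of positive definite functions: one substitutes a fixed morphism for every vertex of the two trees and evaluates the diagram. If the morphism is a crossing the diagram is a link. Aiello, Conti and Jones \cite{ACJ} showed in this way that the HOMFLYPT polynomial, normalised and evaluated at suitable roots of unity, is positive definite on the oriented subgroup $\vec F<F$.

A principal use of such functions is to approximate the constant function $1$. For $F$, $T$ and $V$ this can be done with positive definite functions vanishing at infinity \cite{Fa}, and for $F$ and $T$ Jones' method produces them \cite{BJ}. Finite support is harder to come by. It is now known that $F$ is not amenable \cite{OAI}, and Fujiwara \cite{Fu} deduced that it is not weakly amenable: no sequence of finitely supported functions, bounded in the Herz--Schur norm, converges to $1$.

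The \emph{approximation property} (AP) of Haagerup and Kraus \cite{HK} drops the bound and asks only for weak$^*$ convergence. It is equivalent to the operator approximation property of the reduced C$^*$-algebra. It passes to subgroups, extensions and increasing unions, so the wreath products that obstruct weak amenability \cite{OP,Oz} all have it when their factors do. Groups without it are hard to find. The ones we know of are the non-exact groups (see \cite{Os}), higher rank lattices \cite{LS,HL}, lattices of $\tilde A_2$-buildings \cite{LSW}, and groups containing one of these.

In this paper we show that \emph{the Brin--Thompson groups $nV$, $n\geq 2$, do not have the AP}. The precise statement is Theorem \ref{main}. The proof uses neither Lie groups nor small cancellation, only the way in which $2V$ contains copies of itself. For $F$ and $\vec F$ we fall short of deciding the AP. What we prove for them is Theorem \ref{F}, which extends Fujiwara's theorem from one bounded limit to any finite number of them. The recent results \cite{OAI,Fu} are used only there.

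The argument is a transfinite induction, since a weak$^*$ closure is reached by taking bounded limits over and over. At a successor ordinal we use a variant of the vertex substitution above. Each vertex receives a random element of the group in place of a crossing. This turns a hypothetical approximation of $1$ into a summable one on a group that admits none. At a limit ordinal we need to know that the approximations cannot improve gradually. This is where the second dimension of $2V$ enters: it allows one to act on $2^k$ commuting copies of the group at once, with a word of length polynomial in $k$.

\section{Multipliers and the approximation property.}

All groups are countable and discrete. A function $\varphi:G\to\mathbb C$ is a (Herz--Schur) \emph{multiplier} if there are bounded maps $\xi,\eta$ from $G$ to a Hilbert space with
\begin{equation}\label{rep}
\varphi(x^{-1}y)=\langle\xi(y),\eta(x)\rangle\qquad(x,y\in G).
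\end{equation}
Its norm $\|\varphi\|$ is the infimum of $\sup\|\xi\|\sup\|\eta\|$. A positive definite function is a multiplier of norm $\varphi(e)$, and $\|\varphi\|_\infty\le\|\varphi\|\le\|\varphi\|_1$. For $q\in\mathbb CG$ write $\varphi(q)=\sum_g q(g)\varphi(g)$. We use the following standard facts, see \cite[Appendix D]{BO} and \cite{HK}.

\begin{enumerate}
\item The infimum defining $\|\varphi\|$ is attained.
\item Call $q\in\mathbb CG$ \emph{elementary} if $q=\sum_{x,y}A_{xy}u_xv_y\,\delta_{x^{-1}y}$, where $A$ is a finitely supported matrix of operator norm at most $1$ and $\|u\|_2,\|v\|_2\le1$. Then $\|\varphi\|=\sup|\varphi(q)|$ over the elementary $q$. In particular the unit ball is closed under pointwise limits.
\item The multipliers form the dual of a completion of $\mathbb CG$. On bounded sets the weak$^*$ topology is that of pointwise convergence.
\end{enumerate}
By definition $G$ has the AP if $1$ lies in the weak$^*$ closure of the finitely supported functions. We reach this closure in stages, an idea that goes back to Banach.

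\begin{definition}
For every ordinal $\alpha$ we define a space of multipliers $S_\alpha(G)$, and we let $K_\alpha(G)$ be the pointwise closure of its unit ball. The space $S_0(G)$ consists of the finitely supported functions, and
$$S_{\alpha+1}(G)=\bigcup_{C>0}C\,K_\alpha(G),\qquad S_\lambda(G)=\bigcup_{\alpha<\lambda}S_\alpha(G)\quad\text{for a limit ordinal }\lambda.$$
\end{definition}

The $K_\alpha$ are compact, absolutely convex and increasing. For a limit ordinal $\lambda$, the set $K_\lambda$ is the closure of $\bigcup_{\alpha<\lambda}K_\alpha$. Weak amenability means $1\in S_1(G)$, and weak amenability with constant one means $1\in K_0(G)$.

\begin{proposition}\label{AP}
There is an ordinal $\alpha$ for which $K_\alpha(G)$ is the unit ball of the weak$^*$ closure of $S_0(G)$. The group $G$ has the AP if and only if $1\in K_\alpha(G)$ for some $\alpha$.
\end{proposition}
\begin{proof}
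By induction every $S_\alpha$ and $K_\alpha$ lies in the weak$^*$ closure of $S_0$. For reasons of cardinality $K_{\alpha+1}=K_\alpha$ for some $\alpha$. Then the unit ball of $S_{\alpha+1}$ is $K_\alpha$, which is weak$^*$ closed. So $S_{\alpha+1}$ is weak$^*$ closed by the Krein--\v Smulian theorem. Finally $\|1\|=1$.
\end{proof}

Let $\iota:G\to G'$ be an injective homomorphism and $a,b\in G'$. The map $\varphi\mapsto\varphi(a\,\iota(\cdot)\,b)$ is contractive, is pointwise continuous and preserves finite support. By induction
\begin{equation}\label{res}
\text{it sends $S_\alpha(G')$ into $S_\alpha(G)$ and $K_\alpha(G')$ into $K_\alpha(G)$.}
\end{equation}
All probability measures on groups will be finitely supported. For such a measure $\mu$ put
$$r_\alpha(\mu)=\max\{|\varphi(\mu)|:\varphi\in K_\alpha(G)\}\le1 .$$
By \eqref{res} this number does not increase if $\mu$ is pushed forward by an injective homomorphism or convolved with another probability measure. The next proof adapts the argument of Cowling and Haagerup \cite{CH} for the multiplicativity of their constant.

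\begin{proposition}\label{tensor}
If $\mu_1,\mu_2$ are probability measures on $G_1,G_2$, then $r_\alpha(\mu_1\otimes\mu_2)\le r_\alpha(\mu_1)\,r_\alpha(\mu_2)$.
\end{proposition}
\begin{proof}
It is enough to consider $\varphi$ in the unit ball of $S_\alpha(G_1\times G_2)$. Let $q\in\mathbb CG_2$ be elementary. The function $g\mapsto\varphi(\delta_g\otimes q)$ belongs to $S_\alpha(G_1)$ by \eqref{res}. It has norm at most $1$, because a tensor product of elementary elements is elementary. Hence $|\varphi(\mu_1\otimes q)|\le r_\alpha(\mu_1)$. As $q$ was arbitrary, the function $h\mapsto\varphi(\mu_1\otimes\delta_h)$ has norm at most $r_\alpha(\mu_1)$. It belongs to $S_\alpha(G_2)$, and we evaluate it at $\mu_2$.
\end{proof}

Now suppose $\|\varphi\|\le1$. By adding two orthogonal directions to the Hilbert space, one for $\xi$ and one for $\eta$, we may take all the vectors in \eqref{rep} to be unit vectors. Put
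$$\ell(g)=\sqrt{2-2\re\varphi(g)},\qquad L(g)=\sup_x\|\xi(xg)-\xi(x)\| .$$
Then $L$ is symmetric and subadditive. Since $\ell(g)=\|\xi(xg)-\eta(x)\|$ for every $x$, the triangle inequality gives
\begin{equation}\label{length}
L(g)\le\ell(g)+\ell(e),\qquad \ell(g)\le\ell(e)+\|\xi(xg)-\xi(x)\|\quad\text{for every }x .
\end{equation}

\begin{lemma}\label{one}
Let $\mu$ be the uniform measure on a finite generating set containing $e$. Then $r_\alpha(\mu)=1$ if and only if $1\in K_\alpha(G)$.
\end{lemma}
\begin{proof}
If $r_\alpha(\mu)=1$, some $\varphi\in K_\alpha(G)$ has $\varphi(\mu)=1$. Then $\ell$ vanishes on the generating set. By \eqref{length}, $L$ and then $\ell$ vanish on $G$. So $\varphi=1$. The converse is clear.
\end{proof}

\section{Labelling the vertices.}

We first isolate the property of pairs of trees that we need.

\begin{definition}
Let a group $H$ act on a set $X$. A \emph{marking} consists of a countable $H$-set $Y$, an equivariant map $Y\to X$ and a section $\sigma:X\to Y$ of it, subject to the following condition. Put $\sigma_h(x)=h\sigma(h^{-1}x)$. Then the sets
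$$\Delta(h)=\{x\in X:\sigma_h(x)\ne\sigma(x)\}$$
are finite, and $\sum_{h\in H}\delta^{|\Delta(h)|}<\infty$ for some $\delta>0$.
\end{definition}

The two markings below come from the wall structures of Farley \cite{Fa} and of Cornulier, Stalder and Valette \cite{CSV}.

\begin{proposition}\label{markF}
The action of $F$ on the set $\mathbb D$ of dyadic rationals in $(0,1)$ has a marking.
\end{proposition}
\begin{proof}
For $x\in\mathbb D$ let $I_x$ be the standard dyadic interval with midpoint $x$, and let $\sigma(x)$ be the increasing affine bijection $[0,1]\to I_x$. Let $Y$ be the set of the maps $h\circ\sigma(x)$ with $h\in F$ and $x\in\mathbb D$. It is sent to $\mathbb D$ by evaluation at $1/2$. We have $\sigma_h(x)=\sigma(x)$ exactly when $h^{-1}$ maps $I_x$ affinely onto a standard dyadic interval. So $\Delta(h)$ is the set of branching vertices of the range tree in the reduced pair of trees for $h$. There are at most $16^N$ pairs of trees with $N$ such vertices each, and any $\delta<1/16$ will do.
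\end{proof}

Let $\Phi_2$ be the free group on two generators. We write the elements of the lamplighter group $\mathbb Z_2\wr\Phi_2$ as pairs $(A,g)$ with $A\subset\Phi_2$ finite and $g\in\Phi_2$. The product is $(A,g)(A',g')=(A\triangle gA',gg')$.

\begin{proposition}\label{markL}
The action $(A,g)x=gx$ of $\mathbb Z_2\wr\Phi_2$ on $X=\Phi_2$ has a marking.
\end{proposition}
\begin{proof}
View $X$ as the vertex set of the Cayley tree. Let $T(x,g)$ be the set of those $z$ for which the geodesic from $g$ to $z$ contains $x$. Let $Y$ consist of the triples $(x,T,B)$, where $T=T(x,g)$ for some $g$ and $B\subset T$ is finite. The action and the section are
$$(A,g)(x,T,B)=\big(gx,\;gT,\;gB\triangle(A\cap gT)\big),\qquad\sigma(x)=(x,T(x,e),\emptyset).$$
For $h=(A,g)$ we get $\sigma_h(x)=(x,T(x,g),A\cap T(x,g))$. If $g\neq e$, then $T(x,g)\ne T(x,e)$ exactly when $x$ is on the geodesic from $e$ to $g$. Hence, for $h$ different from the identity, $\Delta(h)$ is the vertex set of the subtree spanned by $e$, $g$ and $A$.

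A subtree with $N$ vertices containing $e$ is traced out by a walk of length $2N-2$, so there are at most $16^N$ of them. Each one arises from at most $N2^N\le4^N$ elements $h$. Any $\delta<1/64$ will do.
\end{proof}

We write $G\wr_XH$ for the semidirect product $(\bigoplus_XG)\rtimes H$. Its multiplication is $(f,h)(f',h')=(f\cdot hf',hh')$, where $(hf')(x)=f'(h^{-1}x)$.

\begin{proposition}\label{step}
Suppose that the action of $H$ on $X$ has a marking and that $1\notin K_0(H)$. Let $G$ be a finitely generated group containing a copy of $G\wr_XH$. Then $1\notin K_0(G)$, and for every ordinal $\alpha$
$$1\notin K_\alpha(G)\quad\Longrightarrow\quad1\notin K_{\alpha+1}(G).$$
\end{proposition}
\begin{proof}
The first claim follows from \eqref{res}, since $G$ contains $H$. The group $H$ is infinite, so $|\Delta(h)|$ is unbounded and $X$ is infinite. Thus $G$ contains $G^n$ for every $n$.

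Assume $1\notin K_\alpha(G)$. Lemma \ref{one} gives a measure $\mu$ with $r_\alpha(\mu)<1$. Let $\nu$ be the image of $\mu^{\otimes n}$ under an embedding of $G^n$ in $G$. By Proposition \ref{tensor} we have $r_\alpha(\nu)\le\delta$ for large $n$, where $\delta$ is the constant of the marking. We fix such an $n$.

Let $(\gamma_y)_{y\in Y}$ be independent random elements of $G$ with law $\nu$. For $h\in H$ define a random element of $W=G\wr_XH$ by
$$u_h=(f_h,h),\qquad f_h(x)=\gamma_{\sigma(x)}^{-1}\,\gamma_{\sigma_h(x)} .$$
The function $f_h$ is supported in $\Delta(h)$, so $u_h$ takes finitely many values. For a multiplier $\varphi$ on $W$ put
$$\widetilde\varphi(h)=\E\,\varphi(u_h)\qquad(h\in H).$$

We claim that $\|\widetilde\varphi\|\le\|\varphi\|$. For $h,k\in H$ we have $u_k^{-1}u_h=(f,k^{-1}h)$ with
$$f(x)=f_k(kx)^{-1}f_h(kx)=\gamma_{\sigma_k(kx)}^{-1}\gamma_{\sigma_h(kx)}=\gamma_{k\sigma(x)}^{-1}\,\gamma_{k\sigma_{k^{-1}h}(x)} .$$
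This is $u_{k^{-1}h}$ computed from the labels $(\gamma_{ky})_{y\in Y}$, so it has the same law as $u_{k^{-1}h}$. With $\xi,\eta$ as in \eqref{rep} we obtain
$$\widetilde\varphi(k^{-1}h)=\E\,\langle\xi(u_h),\eta(u_k)\rangle .$$
This is a formula of the type \eqref{rep} in a Hilbert space of random vectors, and the claim follows.

Next let $\varphi$ be in the unit ball of $S_{\alpha+1}(W)$, so that $\varphi\in C\,K_\alpha(W)$ for some $C$. The elements $\sigma(x)$ and $\sigma_h(x)$ of $Y$, for $x\in\Delta(h)$, are all distinct. Hence the $f_h(x)$, $x\in\Delta(h)$, are independent. Their law is $\check\nu*\nu$, where $\check\nu(g)=\nu(g^{-1})$, and $r_\alpha(\check\nu*\nu)\le\delta$. By \eqref{res} the function $f\mapsto\varphi(f,h)$ on $G^{\Delta(h)}$ lies in $C\,K_\alpha(G^{\Delta(h)})$. Proposition \ref{tensor} gives
$$|\widetilde\varphi(h)|\le C\,\delta^{|\Delta(h)|}.$$
So $\widetilde\varphi$ is summable, and is therefore a norm limit of finitely supported functions. Since $\|\widetilde\varphi\|\le1$, we conclude that $\widetilde\varphi\in K_0(H)$, whatever the value of $C$.

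The map $\varphi\mapsto\widetilde\varphi$ is pointwise continuous, so it sends $K_{\alpha+1}(W)$ into $K_0(H)$. It sends $1$ to $1$. Therefore $1\notin K_{\alpha+1}(W)$, and $1\notin K_{\alpha+1}(G)$ by \eqref{res}.
\end{proof}

\begin{theorem}\label{F}
If $G$ is one of $F$, $\vec F$, $T$ and $V$, then $1\notin K_n(G)$ for every finite $n$. If $F$ has the AP, the least $\alpha$ with $1\in K_\alpha(F)$ is an infinite limit ordinal, and it is the same for $\vec F$.
\end{theorem}
\begin{proof}
We embed $F\wr_{\mathbb D}F$ in $F$ by giving each vertex a middle leaf, as in the construction of links in \cite{J3}. For a binary word $w$ let $\hat w$ be obtained by replacing each $1$ by $11$. If $w$ is the address of $I_x$, let $J_x$ be the standard dyadic interval with address $\hat w10$. The $J_x$ have disjoint interiors.

A finite binary tree determines a partition of $[0,1]$ into the intervals with address $\hat u$, for its leaves $u$, and the intervals $J_x$, for its branching vertices $x$. So a pair of trees for $h\in F$ determines an element $\hat h\in F$, which is unchanged if opposing carets are added. The map $h\mapsto\hat h$ is a homomorphism, and $\hat h$ maps $J_x$ affinely onto $J_{h(x)}$ for every $x$. Together with the copies of $F$ supported on the $J_x$, these elements generate $F\wr_{\mathbb D}F$.

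By \cite[Theorem 1.2]{Fu}, $F$ is not weakly amenable, so $1\notin K_0(F)$. Propositions \ref{markF} and \ref{step} show that the least $\alpha$ with $1\in K_\alpha(F)$, if it exists, is neither zero nor a successor. The groups $T$ and $V$ contain $F$. The subgroup $\vec F<F$ is isomorphic to the ternary Thompson group \cite{GS}, so it also contains a copy of $F$. Now apply \eqref{res}.
\end{proof}

\section{The group $2V$ and its diagonals.}

Let $\mathfrak C=\{0,1\}^{\mathbb N}$. A \emph{rectangle} is a set $u\mathfrak C\times v\mathfrak C$, where $u,v$ are finite words. The group $2V$ consists of the homeomorphisms of $\mathfrak C^2$ that have the form $(ux,vy)\mapsto(u'x,v'y)$ on each rectangle of some finite partition. It is finitely generated and simple \cite{Br}. The groups $nV$ are defined in the same way on $\mathfrak C^n$, and they contain $2V$ for $n\geq2$.

From now on $G=2V$. Let $V_1,V_2<G$ be the copies of $V$ acting on the first and on the second coordinate. For $g\in G$ and a word $w$, let $g_w$ be the identity outside $w\mathfrak C\times\mathfrak C$, with
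$$g_w(wx,y)=(wx',y')\qquad\text{where }(x',y')=g(x,y).$$
As $w$ runs over $\{0,1\}^k$, the maps $g\mapsto g_w$ combine to an embedding of $G^{2^k}$ in $G$. For $B\subset\{0,1\}^k$ put $g_B=\prod_{w\in B}g_w$. The \emph{diagonal} $D(g)=g_0g_1$ is an endomorphism of $G$, and $D^k(g)=g_{\{0,1\}^k}$.

\begin{lemma}\label{wreath}
The group $G$ contains $G\wr_XH$, where $H=\mathbb Z_2\wr\Phi_2$ acts on $X=\Phi_2$ as in Proposition \ref{markL}.
\end{lemma}
\begin{proof}
The group in question is the ordinary wreath product $(G\times\mathbb Z_2)\wr\Phi_2$, and $G\times\mathbb Z_2$ embeds in $G\times G<G$. So it suffices to embed $G\wr\Phi_2$. This is the usual ping-pong argument, compare \cite{BB}.

Partition $\mathfrak C$ into five cylinders $U,A_+,A_-,B_+,B_-$. Choose $a,b\in V_1$ with $a(\mathfrak C\setminus A_-)=A_+$ and $b(\mathfrak C\setminus B_-)=B_+$. Every nonempty reduced word in $a$ and $b$ moves $U$ into one of the other four cylinders. So $a$ and $b$ generate a free group, and the translates of $U$ under it are pairwise disjoint. This free group and the copy of $G$ supported on $U\times\mathfrak C$ generate $G\wr\Phi_2$.
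\end{proof}

Let $s\in V_2$ be the involution that changes the first letter of the second coordinate. As $G$ is simple and finitely generated, it has a generating set
$$\Sigma=\{e,t^{(1)},\dots,t^{(m)}\}$$
in which every $t^{(i)}$ is conjugate to $s$. We write $|g|$ for the word length with respect to $\Sigma$. In the next two lemmas the two coordinates serve as the two halves of a tape, a point of view familiar from \cite{Bi,CS}.

\begin{lemma}\label{diag}
For every $g\in G$ we have $|D^k(g)|=O(k^2)$ as $k\to\infty$.
\end{lemma}
\begin{proof}
The elements with this property form a subgroup $G_0$. It contains $V_2$, on which $D$ is the identity. Let $\beta(ax,y)=(x,ay)$, for $a\in\{0,1\}$, be the baker's map. Then
\begin{equation}\label{baker}
D^k(v)=\beta^{-k}v\beta^k\qquad(v\in V_1),
\end{equation}
so $G_0$ contains $V_1$. If $\tau\in V_1$ exchanges the first two letters, then $D(\beta)=\beta\tau$. Hence $D^k(\beta)=\beta\,\tau\,D(\tau)\cdots D^{k-1}(\tau)$, and $\beta\in G_0$ by \eqref{baker}.

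For disjoint rectangles $R=u\mathfrak C\times v\mathfrak C$ and $R'=u'\mathfrak C\times v'\mathfrak C$, let $(R\,R')$ be the involution exchanging $(ux,vy)$ and $(u'x,v'y)$. By subdividing one sees that a conjugate of such a transposition is a product of transpositions. Since $G$ is simple, the transpositions generate it. It remains to show that they lie in $G_0$.

If $v$ and $v'$ have the same length $j$, then $\beta^{-j}(R\,R')\beta^j\in V_1$. If $v\mathfrak C$ and $v'\mathfrak C$ are disjoint and do not cover $\mathfrak C$, conjugation by an element of $V_2$ reduces us to that case. In general we may subdivide so that $v$ and $v'$ have length at least $2$. Choose $v''$ of length $2$ that is a prefix of neither, and put $R''=\mathfrak C\times v''\mathfrak C$. Then $(R\,R')=(R\,R'')(R'\,R'')(R\,R'')$, and the factors are of the kind just treated.
\end{proof}

We identify $\{0,1\}^k$ with the vector space $\mathbb F_2^k$ and count the empty set as an affine subspace.

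\begin{lemma}\label{affine}
There is a constant $c$ such that $|t_B|\le ck^4$ for all $k\geq1$, all $t\in\Sigma$ and all affine subspaces $B\subset\mathbb F_2^k$.
\end{lemma}
\begin{proof}
If $t=hsh^{-1}$, then $t_B=D^k(h)\,s_B\,D^k(h)^{-1}$. By Lemma \ref{diag} it is enough to treat $s$. We may assume that $B$ is nonempty and of codimension $j\geq1$, since otherwise $s_B$ is $e$ or $s$.

For a clopen set $U\subset\mathfrak C$, let $s[U]$ act as $s$ on $U\times\mathfrak C$ and as the identity elsewhere. Then $s_B=s[B\mathfrak C]$, and $v\,s[U]\,v^{-1}=s[vU]$ for $v\in V_1$. Fix $v_0\in V_1$ with $v_0(0x)=00x$ for all $x$. Let $v\in V_1$ act on the first $k$ letters by an invertible affine map taking $0^j\{0,1\}^{k-j}$ onto $B$. Then $vv_0^{j-1}$ conjugates $s[0\mathfrak C]$ to $s_B$.

By Gaussian elimination, $v$ is a product of $O(k^3)$ maps each of which involves only two adjacent letters. Each of these is $D^i(v')$, where $i<k$ and $v'\in V_1$ permutes the four words of length $2$. By \eqref{baker} it has length $O(k)$. So $|v|=O(k^4)$.
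\end{proof}

The following is the isolation lemma of Valiant and Vazirani \cite{VV}. We include the proof.

\begin{lemma}\label{VV}
There is a random affine subspace $B\subset\mathbb F_2^k$ such that, for every nonempty $\Omega\subset\mathbb F_2^k$, the probability that $|B\cap\Omega|=1$ is at least $1/(6(k+1))$.
\end{lemma}
\begin{proof}
Choose $j$ uniformly in $\{1,\dots,k+1\}$, and let $B$ be the zero set of a uniformly random affine map $\mathbb F_2^k\to\mathbb F_2^j$. For one value of $j$ the number $\lambda=2^{-j}|\Omega|$ lies in $(1/4,1/2]$. Given this $j$, the events $w\in B$ are pairwise independent, each of probability $2^{-j}$. So $N=|B\cap\Omega|$ equals $1$ with conditional probability at least $\E N-\E N(N-1)\geq\lambda-\lambda^2>1/6$.
\end{proof}

Let $\mu$ be the uniform measure on $\Sigma$, and let $\mu_k$ be the image of $\mu^{\otimes2^k}$ under the embedding of $G^{2^k}$ in $G$. A typical element for $\mu_k$ is exponentially long. Multipliers of norm one do not see this.

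\begin{proposition}\label{poly}
There is a polynomial $P$ such that, for all $k\geq1$ and every multiplier $\varphi$ on $G$ with $\|\varphi\|\le1$,
$$1-\re\varphi(\mu_k)\le P(k)\,\big(1-\re\varphi(\mu)\big).$$
\end{proposition}
\begin{proof}
Take $\xi$, $\ell$ and $L$ as in \eqref{length} and put $\theta=\max_{t\in\Sigma}\ell(t)$. Then
$$\theta^2\le2|\Sigma|\,(1-\re\varphi(\mu)),\qquad L(g)\le2\theta|g|\quad(g\in G).$$

Fix $t\in\Sigma$. Since $t^2=e$, the map $A\mapsto t_A$ is a homomorphism from the group of all subsets of $\mathbb F_2^k$ under symmetric difference. Expand $\zeta(A)=\xi(t_A)$ in characters,
$$\zeta(A)=\sum_{\Omega\subset\mathbb F_2^k}(-1)^{|A\cap\Omega|}\,\hat\zeta(\Omega).$$
For any subset $B$, the average over all subsets $A$ satisfies
\begin{equation}\label{fourier}
\E_A\|\zeta(A\triangle B)-\zeta(A)\|^2=4\sum_{|B\cap\Omega|\text{ odd}}\|\hat\zeta(\Omega)\|^2 .
\end{equation}
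If $B$ is affine, the left side is at most $L(t_B)^2\le(2c\,\theta k^4)^2$ by Lemma \ref{affine}. Averaging over the random subspace of Lemma \ref{VV} gives
$$4\sum_{\Omega\ne\emptyset}\|\hat\zeta(\Omega)\|^2\le6(k+1)\,(2c\,\theta k^4)^2 .$$
Now let $B$ be an arbitrary subset. By \eqref{fourier} there is an $A$ with
$$\|\xi(t_At_B)-\xi(t_A)\|\le2c\,\theta k^4\sqrt{6(k+1)} .$$
Applying both inequalities of \eqref{length}, we get $L(t_B)\le c'\theta k^5$ for a constant $c'$ independent of $\varphi$, $k$, $t$ and $B$.

Every $g$ in the support of $\mu_k$ is a product $t^{(1)}_{B_1}\cdots t^{(m)}_{B_m}$. Hence $\ell(g)\le\ell(e)+L(g)\le(1+mc'k^5)\,\theta$. Since $1-\re\varphi(g)=\ell(g)^2/2$, we may take $P(k)=|\Sigma|\,(1+mc'k^5)^2$.
\end{proof}

\begin{proposition}\label{gap}
There is an $\varepsilon>0$ such that, for every ordinal $\alpha$, either $r_\alpha(\mu)=1$ or $r_\alpha(\mu)\le1-\varepsilon$.
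\end{proposition}
\begin{proof}
Fix $k$ such that $n=2^k$ and $p=P(k)$ satisfy $n\geq2p$. Write $r_\alpha(\mu)=1-a$ and choose $\varphi\in K_\alpha(G)$ with $\varphi(\mu)=1-a$. Propositions \ref{poly} and \ref{tensor} give
$$1-pa\;\le\;\re\varphi(\mu_k)\;\le\;r_\alpha(\mu_k)\;\le\;(1-a)^n\;\le\;\frac1{1+na}.$$
Thus $(n-p)a\le npa^2$. So either $a=0$ or $a\geq(n-p)/(np)\geq1/(2p)$.
\end{proof}

We now have both halves of the induction.

\begin{theorem}\label{main}
There are an $\varepsilon>0$ and a finitely supported probability measure $\mu$ on $2V$ such that
$$|\varphi(\mu)|\le(1-\varepsilon)\,\|\varphi\|$$
for every multiplier $\varphi$ in the weak$^*$ closure of the finitely supported functions. In particular $nV$ does not have the approximation property for any $n\geq2$.
\end{theorem}
\begin{proof}
Take $\mu$ and $\varepsilon$ as in Proposition \ref{gap}. By Proposition \ref{AP} it suffices to show that $r_\alpha(\mu)\le1-\varepsilon$ for every ordinal $\alpha$.

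The wreath product of a nontrivial group by a nonamenable group is not weakly amenable (\cite{Oz}; for constant one, which is all we need, \cite{OP}). So $1\notin K_0(\mathbb Z_2\wr\Phi_2)$. By Proposition \ref{markL} and Lemma \ref{wreath}, Proposition \ref{step} applies to $G=2V$. Together with Lemma \ref{one} it says that $r_0(\mu)<1$, and that $r_\alpha(\mu)<1$ implies $r_{\alpha+1}(\mu)<1$. By Proposition \ref{gap}, each of these strict inequalities improves to the bound $1-\varepsilon$. At a limit ordinal $\lambda$ we have $r_\lambda(\mu)=\sup_{\alpha<\lambda}r_\alpha(\mu)\le1-\varepsilon$. This completes the induction.

The constant function $1$ violates the inequality, so $2V$ does not have the AP. Neither does any group containing $2V$, by \eqref{res} and Proposition \ref{AP}.
\end{proof}

\begin{remark}
By \cite[Theorem 2.1]{HK}, for $n\geq2$ the reduced C$^*$-algebra of $nV$ does not have the operator approximation property, and its group von Neumann algebra does not have the weak$^*$ operator approximation property. The theorem leaves open whether these groups are exact.
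\end{remark}

\begin{remark}
For $F$ and $\vec F$ the only missing ingredient is the conclusion of Proposition \ref{gap}, and it cannot be obtained in the same way. With the marking of Proposition \ref{markF}, the number $2|\Delta(h)|$ is the squared distance in $\ell^2(Y)$ between the indicator functions of $\sigma(\mathbb D)$ and $h\sigma(\mathbb D)$. So the functions $e^{-t|\Delta(h)|}$, $t>0$, are positive definite on $F$. Letting $t\to0$ shows that the analogue of Proposition \ref{poly} for $F$ requires $P(k)$ to be at least a constant times $2^k$.
\end{remark}

\end{document}
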